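\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\dR}{\mathbb{R}}
\newcommand{\dF}{\mathbb{F}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LIN}{\mathrm{LIN}}
\newcommand{\XOR}{\mathrm{XOR}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tri}{Tribes}
\DeclareMathOperator{\Maj}{Maj}
\DeclareMathOperator{\Poi}{Poi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}

\title{A noise absorption method for the hardness of exact tensor completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
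We study the cost of completing a low-rank tensor of order $k$ and side $n$ from uniformly sampled entries that are observed \emph{exactly}. Efficient algorithms use about $n^{k/2}$ entries, whereas $O(n)$ suffice in principle for approximate recovery. Existing reductions account for this gap only when the entries are noisy, and at rank one the gap vanishes together with the noise. We give a reduction that removes the noise altogether. It turns noisy $k$-sparse linear equations into exact, uniformly located entries of a tensor with constant CP-rank, orthogonal $\pm1$ factors and bounded condition number, losing only a constant factor in the sample size. Hence, for every $k\geq3$ and $\eps>0$, weak recovery from $n^{k/2-\eps}$ exact entries is impossible in polynomial time, provided that low-noise $k$-XOR on blocks of constantly many bits is hard below its spectral threshold. Sparse LWE with narrow Gaussian noise gives the same bound for multilinear rank $n^{o(1)}$. From ordinary low-noise XOR (sparse LPN), we obtain a lower bound whose exponent tends to infinity with $k$. As a by-product, sparse LPN implies that Goldreich's local generator, with an explicit predicate, is pseudorandom at any prescribed polynomial stretch.
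\end{abstract}

\section{Introduction}

Tensor completion asks for the reconstruction of a low-rank tensor $T\in(\dR^n)^{\otimes k}$ from a random sample of its entries. For fixed order and rank, a nearly linear number of entries determines $T$ under mild conditions \cite{GPY,HT}. The polynomial-time algorithms for incoherent tensors use many more, namely $\tilde O(n^{k/2})$ \cite{JO,BM,PS,MS,XY,LM}. Stephan and Zhu \cite{SZ} removed the logarithmic factors for weak recovery: their non-backtracking wedge operator finds vectors correlated with the factors of an orthogonal tensor from $O(n^{k/2})$ entries.

The usual explanation for the exponent $k/2$ is due to Barak and Moitra \cite{BM}, who related \emph{noisy} tensor completion to the refutation of random constraint satisfaction problems. Later reductions \cite{BBTV,BH} also produce noisy observations. However, many of the algorithmic results, including those of \cite{JO,PS,XY,LM,SZ}, concern a tensor of exactly low rank observed without noise, and the distinction matters. A noiseless rank-one sign tensor is a linear system over $\dF_2$, which Gaussian elimination solves from $\tilde O(n)$ entries \cite{SZ}; see also \cite{GL}. Sum-of-squares and low-degree lower bounds hold for this easy problem too, so they cannot decide whether the noiseless problem is hard. For higher rank, the evidence for a gap has been the absence of better algorithms; see the discussions in \cite{HT,LMSZ}. This leaves a basic question:

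\emph{Are $n^{k/2}$ entries needed to complete an incoherent low-rank tensor efficiently when there is no noise at all?}

We give a positive answer, up to a factor $n^{\eps}$, by reduction from noisy sparse linear equations. The reduction must output values that lie exactly on a low-rank tensor, although it knows neither the tensor nor which of its input equations are wrong. It must also place these values at locations that are uniform and independent of the tensor. We meet both requirements with functions that \emph{absorb} the noise, in a sense defined in Section~\ref{sec:setting}. An informal summary follows; the precise statements are Theorems~\ref{thm:reduction} and~\ref{thm:tight}.

\begin{theorem}[Exact tensor completion, informal]
Let $k\geq 3$ and $\eps>0$. Assume that low-noise $k$-XOR on blocks of constantly many bits is hard below its spectral threshold. Then there is a constant $r$ such that no polynomial-time algorithm weakly recovers all orthogonal, perfectly incoherent, well-conditioned tensors of rank $r$ from $n^{k/2-\eps}$ exact, uniformly sampled entries.
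\end{theorem}

These tensors satisfy the hypotheses of \cite{SZ}, so the exponent obtained there is conditionally optimal. We give two further versions of the result. Sparse learning with errors (LWE) \cite{JLS} yields the same exponent for multilinear rank $n^{o(1)}$ (Theorem~\ref{thm:lwe}). Ordinary noisy XOR, with one bit per variable, yields an exponent that is not sharp but tends to infinity with $k$ (Theorem~\ref{thm:scalar}).

The last version has a consequence in cryptography. The output of Goldreich's generator \cite{Gol,App} on a random hypergraph is a list of exact entries of a low-rank tensor. Its security is thus itself an assumption on noiseless completion, and it has been treated as separate from the hardness of noisy XOR. We derive the former from the latter (Theorem~\ref{thm:prg}).

The idea of replacing noise by a deterministic function comes from learning with rounding \cite{BPR}. There, errors are avoided by taking a modulus larger than the sample size, which would destroy the low rank in our setting. The closest earlier argument is the rejection sampling of Bogdanov, Guo, Masny, Richelson and Rosen \cite{BGMRR}. It works for a small modulus when the noise is exactly uniform on a rounding interval, and our Lemma~\ref{lem:rejection} generalizes it. Ding, Jain and Komargodski \cite{DJK} remove Bernoulli noise by a different, recursive method, in order to build low-depth pseudorandom functions. Our new ingredient is to let the direction of the noise depend on the point at which a sample is accepted, which allows Bernoulli noise to be absorbed in a group of constant size.

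\section{Setting and main results}

\subsection{Detailed setting for exact tensor completion}\label{sec:setting}

An algorithm receives $m$ pairs $(e,T_e)$, where the locations $e\in[n]^k$ are independent and uniform. Our lower bounds also cover the model in which each entry is revealed with probability $m/n^k$: when $1\ll m\ll n^k$, that model can be simulated from $2m$ independent locations with probability $1-o(1)$.

We say that an algorithm \emph{weakly recovers} a class of tensors if there is $c>0$ such that one of the following holds for all large $n$ and all $T$ of side $n$ in the class:
\begin{enumerate}
\item it outputs a tensor $\hat T\ne0$ with $\dE\big[\langle \hat T,T\rangle/(\|\hat T\|_F\|T\|_F)\big]\geq c$;
\item it outputs a unit vector $\hat u$ with $\dE\|P_T\hat u\|^2\geq c$, where $P_T$ is the projection onto the column space of the mode-$1$ unfolding of $T$.
\end{enumerate}
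We rule out both tasks, and therefore also exact completion.

For a list $\nu=(\nu_1,\dots,\nu_r)$ of positive numbers, let $\cO_k(\nu)$ be the class of tensors with entries $\pm1$ that can be written as
\[
T=\sum_{t=1}^r\nu_t\,u_t^{(1)}\otimes\cdots\otimes u_t^{(k)},\qquad u_t^{(j)}\in\{\pm1\}^n,
\]
where for each $j$ the vectors $\ind,u_1^{(j)},\dots,u_r^{(j)}$ are orthogonal. The list $\nu$ will not depend on $n$. The rank and the condition number are then constant, and the factors are as incoherent as possible.

\paragraph{Noisy sparse linear equations}
Let $G$ be a finite abelian group and $\chi$ a distribution on $G$. In the problem $\LIN_k(G,\chi)$ with $N$ variables, a secret $x\in G^N$ is drawn uniformly. Each equation consists of a uniform $k$-tuple of distinct indices $i_1,\dots,i_k$, independent uniform automorphisms $A_1,\dots,A_k\in\Aut(G)$, and a right-hand side $\beta\in G$. In the \emph{planted case},
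\[
\beta=A_1x_{i_1}+\dots+A_kx_{i_k}+\xi,\qquad \xi\sim\chi .
\]
In the \emph{null case}, $\beta$ is uniform and independent of everything else. The equations are independent given $x$. The problem is \emph{hard} with a given number of equations if every randomized polynomial-time algorithm distinguishes the two cases with advantage $o(1)$.

We write $\XOR_{k,D}(\eta)$ when $G=\dF_2^D$ and the $D$ bits of $\xi$ are independent Bernoulli variables of mean $\eta$. For $D=1$, this is the usual noisy $k$-XOR problem, also called sparse LPN.

\paragraph{Group tensors}
Let $f:G\to\dR$ and $z=(z^{(1)},\dots,z^{(k)})$ with $z^{(j)}\in G^\ell$. We index each mode by $[\ell]\times G$, so that $n=\ell|G|$, and define
\begin{equation}\label{eq:tensor}
T_{f,z}\big((i_1,g_1),\dots,(i_k,g_k)\big)=f\Big(\sum_{j=1}^k\big(z^{(j)}_{i_j}+g_j\big)\Big).
\end{equation}
Expanding $f=\sum_\psi\hat f(\psi)\psi$ in the characters of $G$ gives
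\begin{equation}\label{eq:fourier}
T_{f,z}=\sum_\psi\hat f(\psi)\,u_\psi^{(1)}\otimes\cdots\otimes u_\psi^{(k)},\qquad u_\psi^{(j)}(i,g)=\psi\big(z_i^{(j)}+g\big).
\end{equation}
Summing over $g$ shows that the vectors $u^{(j)}_\psi$ in each mode are orthogonal. In particular, if $G=\dF_2^D$ and $f:G\to\{\pm1\}$ is \emph{balanced} (has mean zero), then $T_{f,z}\in\cO_k(\nu)$ for every $z$, where $\nu$ lists the nonzero values of $|\hat f(\psi)|$.

A \emph{null pair} is a pair $(e,f(U))$, where the location $e$ and the element $U\in G$ are independent and uniform. For random $z$, we say that $T_{f,z}$ is \emph{pseudorandom at $m$ entries} if every polynomial-time algorithm distinguishes $m$ sampled entries from $m$ independent null pairs with advantage $o(1)$.

\paragraph{Intuition for noise absorption}
An equation with $A_1=\dots=A_k=\phi^{-1}$ gives us $y=s+\phi\xi$, where $s=x_{i_1}+\dots+x_{i_k}$, and we would like to output $f(s)$. For $\XOR_{k,D}(\eta)$ and any balanced $f$, the guess $f(y)$ is wrong with probability at least $\eta$. This is too often: we need an error probability $o(1/m)$, and for $\eta=o(1/m)$ the equations can be solved by elimination. We could instead discard the samples for which $y$ is close to the boundary between the level sets of $f$. The values would then be correct, but the locations would depend on the tensor.

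The way out is that closeness to the boundary depends on $\phi$. Take the AND of $L$ bits at the point $(0,1,\dots,1)$. In the standard basis, one error changes its value. If the first basis vector is replaced by $(1,\dots,1)$, then $L$ errors are needed. We construct a balanced function for which \emph{every} point is far from the boundary in some basis, so that no point has to be discarded. The property we need is the following.

\begin{definition}[Absorption]\label{def:absorb}
A function $f:G\to\dR$ \emph{absorbs $\chi$ with error $\theta$} if there is a random pair $(c,\phi)\in G\times\Aut(G)$, independent of $\xi\sim\chi$, such that
\[
c-\phi\xi\ \text{ is exactly uniform on } G\qquad\text{and}\qquad \dP\big(f(c-\phi\xi)\neq f(c)\big)\leq\theta .
\]
\end{definition}

\subsection{Hardness assumptions}

Spectral methods solve noisy $k$-XOR with about $N^{k/2}$ equations. With $N^{k/2-\eps}$ equations, the known algorithms take time $\exp(N^{\Omega(1)})$ unless the noise is very small \cite{RRS,SH,CSZ}. We write $\eta_\delta=1/\lceil N^\delta\rceil$. Each of our lower bounds uses exactly one of the following three conjectures.

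\begin{conjecture}[Sparse LPN]\label{conj:scalar}
There is $\delta\in(0,1)$ such that, for all fixed $k\geq3$ and $\eps>0$, the problem $\XOR_{k,1}(\eta_\delta)$ is hard with $N^{k/2-\eps}$ equations.
\end{conjecture}

\begin{conjecture}[Sparse LPN on blocks]\label{conj:block}
For all $k\geq3$ and $\eps>0$, there is $\delta\in(0,1)$ such that, for every fixed $D$, the problem $\XOR_{k,D}(\eta_\delta)$ is hard with $N^{k/2-\eps}$ equations.
\end{conjecture}

\begin{conjecture}[Sparse LWE with narrow noise]\label{conj:lwe}
There is $\sigma>0$ such that the following holds for the discrete Gaussian distribution $\chi(j)\propto e^{-j^2/2\sigma^2}$ on $\dZ$. For all fixed $k\geq3$ and $\eps>0$, and all sequences of primes $q=N^{o(1)}$, the problem $\LIN_k(\dZ_q,\chi\bmod q)$ is hard with $N^{k/2-\eps}$ equations.
\end{conjecture}

\subsection{Main results for low-CP-rank tensor completion}

Our first result is an unconditional reduction. When $k$ divides $N$, we cut $x\in G^N$ into $k$ consecutive pieces of length $\ell=N/k$, and write $T_{f,x}$ for the corresponding tensor \eqref{eq:tensor}.

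\begin{theorem}[Noise removal]\label{thm:reduction}
Fix $k\geq3$ and $\delta\in(0,1)$. There are an integer $D=O((k/\delta)^3)$, an explicit balanced function $f:\dF_2^D\to\{\pm1\}$, and an algorithm with the following properties. Given $m\leq N^k$, it reads an expected number $O(m)$ of equations of $\XOR_{k,D}(\eta_\delta)$ and outputs $m$ pairs, in expected time $\tilde O(m)$. Up to $o(1)$ in total variation, the output consists of:
\begin{enumerate}
\item $m$ exact entries of $T_{f,x}$ at independent uniform locations, in the planted case and for every secret $x$;
\item $m$ independent null pairs, in the null case.
\end{enumerate}
\end{theorem}

The reduction preserves the order $k$, and it preserves the dimension and the sample size up to constant factors. It therefore transfers the threshold without loss in the exponent.

\begin{theorem}[Sharp exponent]\label{thm:tight}
Assume Conjecture~\ref{conj:block}. For all $k\geq3$ and $\eps>0$, there is a list $\nu$ such that no polynomial-time algorithm weakly recovers $\cO_k(\nu)$ from $n^{k/2-\eps}$ exact entries.
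\end{theorem}

Our next result uses only equations on single bits. It shows that the gap between the statistical and the computational sample size exceeds any fixed power of $n$ once the order is large.

\begin{theorem}[Hardness from ordinary noisy XOR]\label{thm:scalar}
Assume Conjecture~\ref{conj:scalar}. For every integer $\alpha\geq1$, there are a list $\nu$ and an integer $k_0=O(\alpha^7/\delta^6)$ such that, for every $k\geq k_0$, no polynomial-time algorithm weakly recovers $\cO_k(\nu)$ from $n^{\alpha}$ exact entries.
\end{theorem}

\subsection{Discussion}

\paragraph{Comparison to the upper bounds}
The class $\cO_k(\nu)$ has at most $2^{krn}$ members of side $n$. By a union bound, for a large constant $C$, any member that fits $Cn$ sampled entries agrees with $T$ on $99\%$ of all entries, with high probability. On the algorithmic side, the amplitude and delocalization parameters $K$ and $\kappa$ of \cite{SZ} both equal $1$ on this class, and \cite[Theorem~3]{SZ} achieves weak recovery, in the second sense, from $O(n^{k/2})$ entries. Under Conjecture~\ref{conj:block}, the sample exponent for orthogonal sign tensors of bounded rank is thus $1$ with unlimited time and exactly $k/2$ in polynomial time.

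\paragraph{The assumptions}
Sparse LPN goes back to \cite{Ale}, and versions with inverse-polynomial noise are used in \cite{ABW,RVV}. Below the spectral threshold, the polynomial-time attacks we know of require noise smaller than $N^{-1/2}$ \cite{CSZ}, whereas any $\delta>0$ serves our purpose. Sparse LWE was introduced in \cite{JLS}; we need it with noise of constant width.

Conjecture~\ref{conj:block} is our formulation, and we do not know whether it follows from Conjecture~\ref{conj:scalar}. It concerns binary equations of bounded weight with independent noise, on a random matrix with block structure. The standard evidence for the hardness of such systems is a large dual distance \cite{Ale,ADINZ}, and this evidence is the same for every $D$.

\begin{proposition}\label{prop:evidence}
Consider at most $N^{k/2-\eps}$ planted equations of $\LIN_k(G,\chi)$, and let $0<\gamma<\min\{1,2\eps/(k-2)\}$. With probability $1-o(1)$ over the left-hand sides, any $N^\gamma$ of the right-hand sides are independent and uniform. For $\XOR_{k,D}(\eta)$, moreover, every nonzero linear form in the bits of the right-hand sides has bias at most $(1-2\eta)^{N^\gamma}$.
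\end{proposition}

In Conjecture~\ref{conj:block}, one may take $\delta<\gamma$, which makes all these biases at most $\exp(-N^{\Omega(1)})$.

\paragraph{Scope of the results}
We obtain the sharp exponent from Conjecture~\ref{conj:block} or~\ref{conj:lwe}, but not from Conjecture~\ref{conj:scalar}. The rank in Theorem~\ref{thm:tight} is a large constant, at most $2^D$, and we do not know the smallest hard rank. The factors in \eqref{eq:fourier} are multiplicatively dependent, so the theorems make no claim about tensors with generic or independent random factors. Finally, the factor $n^{\eps}$ leaves open the behavior at $d\,n^{k/2}$ entries for bounded $d$, which is the scale studied in \cite{SZ}.

\subsection{Application in low-multilinear-rank tensor completion}

Definition~\ref{def:absorb} is not specific to characteristic two. For suitable primes $q$, a small modification of the Legendre symbol absorbs bounded integer noise. Its Fourier transform is nearly flat, so the resulting tensors are almost perfectly conditioned.

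\begin{theorem}[Sharp exponent from sparse LWE]\label{thm:lwe}
Assume Conjecture~\ref{conj:lwe}, and let $k\geq3$ and $\eps>0$. There is a constant $C$ such that no polynomial-time algorithm weakly recovers the following class from $n^{k/2-\eps}$ exact entries. The tensors have entries of absolute value in $[1/2,2]$. The unfolding along each mode has rank at most $e^{C\sqrt{\log n}}$, condition number at most $2$, and an orthonormal basis of left singular vectors with entries bounded by $\sqrt{2/n}$.
\end{theorem}

\subsection{Application in local pseudorandom generators}

Goldreich's generator \cite{Gol} applies a fixed predicate to random tuples of seed bits. It is the main candidate for a pseudorandom generator of constant locality and polynomial stretch \cite{App,AL}, and its security is a common starting point for hardness results in learning \cite{DV}. From sparse LPN, earlier work obtains local generators of \emph{linear} stretch \cite{AIK}, or of polynomial stretch with a \emph{structured}, non-uniform seed \cite{RVV,ABCM}. To our knowledge, the following is the first such derivation with polynomial stretch and a uniform seed.

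\begin{theorem}[Goldreich's generator from sparse LPN]\label{thm:prg}
Assume Conjecture~\ref{conj:scalar}. For every integer $\alpha\geq1$, there are an integer $k$ and an explicit balanced predicate $P:\dF_2^k\to\{\pm1\}$ with the following property. Let $x^{(1)},\dots,x^{(k)}\in\dF_2^\ell$ be independent and uniform. Given $\ell^\alpha$ independent uniform tuples $(i_1,\dots,i_k)\in[\ell]^k$, every polynomial-time algorithm distinguishes the values $P(x^{(1)}_{i_1},\dots,x^{(k)}_{i_k})$ from independent uniform signs with advantage $o(1)$.
\end{theorem}

\section*{Organization of the appendix}
Appendix~\ref{app:rejection} shows that any absorbing function gives a reduction. The remaining appendices proceed as follows.
\begin{enumerate}
\item In Appendix~\ref{app:bernoulli}, we construct a function that absorbs Bernoulli noise and prove Theorem~\ref{thm:reduction}. This is the main step.
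\item In Appendix~\ref{app:recovery}, we pass from pseudorandomness to the failure of weak recovery and prove Theorem~\ref{thm:tight}.
\item In Appendix~\ref{app:scalar}, we realize the same construction with trees of scalar equations and prove Theorems~\ref{thm:scalar} and~\ref{thm:prg}.
\end{enumerate}
Appendices~\ref{app:lwe} and~\ref{app:evidence} contain the proofs of Theorem~\ref{thm:lwe} and Proposition~\ref{prop:evidence}.

\appendix

\section{From absorption to a reduction}\label{app:rejection}

Throughout the proofs, random choices with explicit probabilities are implemented to accuracy $N^{-C}$ for a large constant $C$. This adds $o(1)$ to all total variation distances, and we do not mention it again.

Let $E$ be a finite set and $s:E\to G$ a fixed, unknown map. A \emph{probe} for $s$ is a procedure that takes an automorphism $\phi$ and returns a pair $(e,y)$, independently of earlier calls, where $e$ is uniform on $E$ and:
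\begin{itemize}
\item in the planted case, $y=s(e)+\phi\xi$, with $\xi\sim\chi$ independent of $e$;
\item in the null case, $y$ is uniform on $G$ and independent of $e$.
\end{itemize}

\begin{lemma}[Rejection sampling]\label{lem:rejection}
Suppose that $f$ absorbs $\chi$ with error $\theta$. In one trial, draw $(c,\phi)$ as in Definition~\ref{def:absorb}, call the probe with $\phi$, and accept if $y=c$. Repeat until a trial is accepted, and output $(e,f(c))$. Then each trial is accepted with probability $1/|G|$, and the output is within $|G|\theta$ in total variation of:
\begin{enumerate}
\item $(e,f(s(e)))$ with $e$ uniform, in the planted case;
\item $(e,f(U))$ with $e$ and $U$ independent and uniform, in the null case.
\end{enumerate}
\end{lemma}

\begin{proof}
In the planted case, $e$, $\xi$ and $(c,\phi)$ are independent, and the trial is accepted if and only if $c-\phi\xi=s(e)$. Since $c-\phi\xi$ is uniform, this has probability $1/|G|$ for every value of $e$. The accepted location is therefore exactly uniform. Moreover,
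\[
\dP\big(f(c)\neq f(s(e))\mid\text{accept}\big)
=|G|\;\dP\big(c-\phi\xi=s(e),\ f(c)\neq f(c-\phi\xi)\big)\leq|G|\theta .
\]
In the null case, acceptance has probability $1/|G|$ and is independent of $(e,c)$. So $e$ is uniform and independent of $f(c)$. The law of $f(c)$ is within $\theta$ of the law of $f(c-\phi\xi)$, which is that of $f(U)$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Suppose that $f$ absorbs $\chi$ with error $\theta$, and that $k$ divides $N$. From an expected number of at most $m|G|(k|\Aut(G)|)^k$ equations of $\LIN_k(G,\chi)$, one can produce $m$ pairs whose law is within $m|G|\theta$ of that of $m$ sampled entries of $T_{f,x}$ in the planted case, for every $x$, and of $m$ independent null pairs in the null case.
\end{proposition}

\begin{proof}
Let $V_1,\dots,V_k$ be the consecutive pieces of $[N]$. Put $E=\prod_j(V_j\times G)$ and $s(e)=\sum_j(x_{i_j}+g_j)$, so that $T_{f,x}(e)=f(s(e))$. We build a probe for $s$.

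Given $\phi$, read equations until one satisfies $i_j\in V_j$ and $A_j=\phi^{-1}$ for all $j$. Each equation does so with probability at least $(k|\Aut(G)|)^{-k}$. The selected indices are uniform on $\prod_jV_j$, and the selection is independent of the noise. Draw $g_1,\dots,g_k$ independently and uniformly from $G$, and return
\[
e=\big((i_1,g_1),\dots,(i_k,g_k)\big),\qquad y=\phi\beta+g_1+\dots+g_k .
\]
In the planted case, $y=s(e)+\phi\xi$. In the null case, $y$ is uniform and independent of $e$. It remains to apply Lemma~\ref{lem:rejection} independently $m$ times.
\end{proof}

\section{A function that absorbs Bernoulli noise}\label{app:bernoulli}

\subsection{Preliminaries}

Our changes of basis are described by trees. Let $\tau$ be a tree whose vertices are the coordinates of a binary vector together with an extra root $0$. Define
\begin{equation}\label{eq:phi}
(\phi_\tau\xi)_a=\sum_{b}\xi_b ,
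\end{equation}
where $b$ runs over the non-root vertices of the path from $0$ to $a$, including $a$. Thus an error $\xi_b=1$ flips $b$ and all its descendants. The map $\phi_\tau$ is triangular with unit diagonal, hence invertible. In the trees below, every coordinate is a child of the root unless we say otherwise.

Fix an integer $w\geq1$, and put
\[
L=w+1,\qquad R=Lw+1,\qquad D=2LR+1 .
\]
For an array $u\in\dF_2^{R\times L}$, let $\Tri(u)=1$ if some row of $u$ consists only of ones, and $\Tri(u)=0$ otherwise. This is the tribes function of \cite{BL}. We write a point of $\dF_2^D$ as $(t,u,v)$, with a bit $t$ and two such arrays, and set
\begin{equation}\label{eq:f}
F(t,u,v)=\Maj\big(t,\ \Tri(u),\ 1-\Tri(v)\big),\qquad f=(-1)^F .
\end{equation}
We call the three arguments of $\Maj$ the \emph{votes} of $t$, $u$ and $v$. The bijection $(t,u,v)\mapsto(1-t,v,u)$ changes $F$ into $1-F$, so $f$ is balanced. The Hamming weight of $\xi$ is denoted by $|\xi|$.

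\subsection{Every point is stable in some basis}

\begin{lemma}\label{lem:tribes}
For every $u\in\dF_2^{R\times L}$, there is a tree $\tau$ such that $\Tri(u+\phi_\tau\xi)=\Tri(u)$ whenever $|\xi|\leq w$.
\end{lemma}

\begin{proof}
Write $u'=u+\phi_\tau\xi$. Suppose first that $\Tri(u)=0$. In each row, choose a coordinate $a$ with $u_a=0$, and make every coordinate $b$ of that row with $u_b=1$ a child of $a$. Within the row,
\[
u'_b=\xi_b\quad\text{if }u_b=0,\qquad u'_b=1+\xi_a+\xi_b\quad\text{if }u_b=1 .
\]
If this row of $u'$ consists of ones, then $\xi_a=1$, and hence $\xi_b=1$ for all $L$ coordinates of the row. This is impossible because $L>w$.

Suppose now that $\Tri(u)=1$, and fix a row of ones. To each of its $L$ coordinates $a$, assign $w$ of the other $Lw$ rows, using each row once. Make all zero coordinates of the rows assigned to $a$ children of $a$. If $\xi$ vanishes on the fixed row, that row is unchanged. Otherwise, $\xi_a=1$ for some $a$ in the fixed row, and then $u'_b=1+\xi_b$ for every coordinate $b$ of the $w$ rows assigned to $a$. At most $w-1$ errors remain, so $\xi$ vanishes on one of these rows, which is then a row of ones in $u'$.
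\end{proof}

\begin{lemma}\label{lem:stable}
For every $c\in\dF_2^D$, there is a tree $\tau(c)$ such that $f(c+\phi_{\tau(c)}\xi)=f(c)$ whenever $|\xi|\leq w$.
\end{lemma}

\begin{proof}
Let $c=(t,u,v)$. If both arrays vote for $F(c)$, use the trees of Lemma~\ref{lem:tribes} on $u$ and on $v$, with a common root. Their votes do not change, and they form a majority.

Otherwise, $t$ and exactly one array vote for $F(c)$. Use Lemma~\ref{lem:tribes} on that array, so that its vote does not change. For the other array, let $o$ be the constant array, all zeros or all ones, at which it would vote for $F(c)$. Make each of its coordinates that differs from $o$ a child of the coordinate of $t$.

If there is no error at the coordinate of $t$, then $t$ still votes for $F(c)$. If there is one, the second array becomes $o+\xi'$, where $\xi'$ is the restriction of $\xi$ to that array. Since $|\xi'|<\min(L,R)$, we have $\Tri(o+\xi')=\Tri(o)$, so this array now votes for $F(c)$. In both cases, $F(c)$ has two votes.
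\end{proof}

\subsection{Exact uniformity}

If $c$ were uniform, $c+\phi_{\tau(c)}\xi$ would be uniform only up to an error $O(\eta)$, which we cannot afford over $m$ samples. We remove this error by adjusting the law of $c$.

\begin{proposition}\label{prop:bernoulli}
Let $\xi$ have $D$ independent Bernoulli coordinates of mean $\eta\leq2^{-D}/6$. Then the function $f$ in \eqref{eq:f} absorbs the law of $\xi$ with error $2^D\eta^{w+1}$, and one can take $\phi=\phi_{\tau(c)}$.
\end{proposition}

\begin{proof}
Define a $2^D\times2^D$ matrix by
\[
M_{sc}=\dP\big(c+\phi_{\tau(c)}\xi=s\big).
\]
Its columns sum to one, and its diagonal entries equal $(1-\eta)^D$. Each off-diagonal entry is the probability that $\xi$ equals a given nonzero vector, and so is at most $\eta$. Therefore
\[
\|I-M\|_{\infty\to\infty}\leq(D+2^D)\eta\leq\tfrac13 .
\]
By the Neumann series, $M$ is invertible and $\|M^{-1}\ind-\ind\|_\infty\leq1/2$. The vector $\lambda=2^{-D}M^{-1}\ind$ is thus positive, and $\ind^\top\lambda=\ind^\top M\lambda=1$.

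Draw $c$ from $\lambda$ and put $\phi=\phi_{\tau(c)}$. Then $c-\phi\xi=c+\phi\xi$ has law $M\lambda$, which is uniform. By Lemma~\ref{lem:stable},
\[
\dP\big(f(c-\phi\xi)\neq f(c)\big)\leq\dP(|\xi|>w)\leq\binom{D}{w+1}\eta^{w+1}\leq 2^D\eta^{w+1}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take $w=\lceil k/\delta\rceil$, so that $D=O((k/\delta)^3)$. For large $N$, Proposition~\ref{prop:bernoulli} applies with $\eta=\eta_\delta\leq N^{-\delta}$. Proposition~\ref{prop:reduction} then uses $O(m)$ equations in expectation, and its total variation error is at most
\[
m\,4^D\eta^{w+1}\leq4^DN^{k-\delta(w+1)}\leq4^DN^{-\delta}.
\]
The vector $\lambda$ solves a linear system of constant size, and each equation is processed in polylogarithmic time.
\end{proof}

\section{From pseudorandomness to the failure of weak recovery}\label{app:recovery}

\begin{lemma}\label{lem:recovery}
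Suppose that $f$ has mean zero, $1/2\leq|f|\leq2$, $|G|=n^{o(1)}$, and $1\ll m\leq n^{O(1)}$. Let $\mathcal C$ be a class that contains all tensors $T_{f,z}$ and is closed under permutations of the first index. If, for some distribution of $z$, the tensor $T_{f,z}$ is pseudorandom at $m|G|\lceil\log n\rceil$ entries, then no polynomial-time algorithm weakly recovers $\mathcal C$ from $m$ entries.
\end{lemma}

\begin{proof}
We turn a recovery algorithm with constant $c>0$ into a distinguisher. Write $T=T_{f,z}$.

\emph{The algorithm outputs a tensor.} Run it on $m$ pairs, and scale its output so that the mean square of the entries of $\hat T$ is one. On $m$ further pairs $(e,b_e)$, compute the average $Z$ of $\hat T_eb_e$. Given $\hat T$ and $T$, the variance of $Z$ is at most $4/m$. For null pairs, its mean is zero. For entries of $T$, its mean is $n^{-k}\langle\hat T,T\rangle$. With probability at least $c/2$, the correlation between $\hat T$ and $T$ is at least $c/2$, and this mean is then at least $c/4$. So the test $Z>c/8$ has advantage at least $c/2-o(1)$.

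\emph{The algorithm outputs a vector.} Each column of the mode-$1$ unfolding of $T$ has the form $(i,g)\mapsto f(z_i^{(1)}+g+g')$ for some $g'\in G$. The column space therefore has dimension at most $|G|$ and is orthogonal to $\ind$.

Take $J=\lceil16|G|/c\rceil$ disjoint batches of $m$ pairs. For each batch, apply a fresh uniform permutation to the first index, run the algorithm, undo the permutation on its output, and project the result onto $\ind^\perp$. This gives vectors $v_1,\dots,v_J$ of norm at most one. Let $\Lambda=\|\sum_jv_jv_j^\top\|$, which is also the norm of their Gram matrix.

For entries of $T$, we have $\Lambda\geq|G|^{-1}\sum_j\|P_Tv_j\|^2$. Given $T$, the terms of this sum are independent and lie in $[0,1]$. The sum has mean $\mu\geq16|G|$ and variance at most $\mu$. By Chebyshev's inequality, it is at least $\mu/2$ with probability at least $3/4$, and then $\Lambda\geq8$.

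For null pairs, the permuted batch is independent of the permutation. The $v_j$ are then independent and have exchangeable coordinates summing to zero, so $\dE\,v_jv_j^\top\preceq I/(n-1)$. Hence
\[
\dE\sum_{j\neq j'}\langle v_j,v_{j'}\rangle^2\leq\frac{J^2}{n-1}=o(1),
\]
and $\Lambda\leq2$ with probability $1-o(1)$. The test $\Lambda>2$ has advantage at least $3/4-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
We may assume that $\eps<1/2$. Take $\delta$ from Conjecture~\ref{conj:block} for $(k,\eps/2)$, take $D$ and $f$ from Theorem~\ref{thm:reduction}, and let $\nu$ list the nonzero values of $|\hat f|$. By \eqref{eq:fourier}, all tensors $T_{f,z}$ lie in $\cO_k(\nu)$. Their side is $n=2^DN/k$.

Let $m=\lceil n^{k/2-\eps}\rceil$. To produce $m2^D\lceil\log n\rceil$ pairs, the reduction reads $o(N^{k/2-\eps/2})$ equations in expectation. By Markov's inequality, stopping it after $N^{k/2-\eps/2}$ equations changes its output with probability $o(1)$. A distinguisher for these pairs would therefore contradict the conjecture. So $T_{f,x}$ is pseudorandom at that many entries, and Lemma~\ref{lem:recovery} applies.
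\end{proof}

\section{Proof of Theorems~\ref{thm:scalar} and~\ref{thm:prg}}\label{app:scalar}

A scalar equation of even arity can be viewed as an edge joining its two halves. A tree of such edges reveals the differences between the parities of its vertices, with noise of exactly the form \eqref{eq:phi}. We use this to build a probe from scalar equations.

Take $\delta$ from Conjecture~\ref{conj:scalar}, let $w=\lceil\alpha/\delta\rceil$, and let $D$ and $f$ be as in Appendix~\ref{app:bernoulli}. Put
\[
h=(\alpha+2)D+1,\qquad k_0=h(D+1)=O(\alpha^7/\delta^6).
\]
Consider $\XOR_{2h,1}(\eta_\delta)$ with $N=k_0\ell$ variables, divided into sets $V_{a,j}$ of size $\ell$, for $0\leq a\leq D$ and $1\leq j\leq h$. Let $E_a=\prod_jV_{a,j}$, and for $e_a\in E_a$ let $X(e_a)\in\dF_2$ be the sum of the $h$ secret bits indexed by $e_a$. On $E=E_0\times\dots\times E_D$, which we identify with $[\ell]^{k_0}$, define
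\begin{equation}\label{eq:s}
s(e)=\big(X(e_a)+X(e_0)\big)_{1\leq a\leq D}\in\dF_2^D .
\end{equation}

\begin{lemma}\label{lem:treeprobe}
Let $\tau$ be a tree on $\{0,\dots,D\}$ rooted at $0$. A call to a probe for $s$ with input $\phi_\tau$ and Bernoulli noise of mean $\eta_\delta$ can be simulated up to $e^{-\Omega(\ell)}$ in total variation. The simulation takes expected polynomial time and an expected number $O(\ell^{h-\alpha-2})$ of fresh equations.
\end{lemma}

\begin{proof}
Say that an equation has type $(a,b)$ if its first $h$ indices form an element of $E_a$ and its last $h$ indices form an element of $E_b$. For $a\ne b$, this happens with probability at least $k_0^{-2h}$, and the resulting pair is uniform on $E_a\times E_b$.

Let $p=\ell^{-\alpha-2}$. For each edge of $\tau$, with parent $a$ and child $b$, collect an independent $\Poi(p\ell^h)$ number of equations of type $(a,b)$. This has the stated cost. The numbers of equations joining the different pairs $(e_a,e_b)$ are independent $\Poi(p\ell^{-h})$ variables. Call $e\in E$ an \emph{embedding} if $e_a$ and $e_b$ are joined for every edge $(a,b)$ of $\tau$.

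We first show that an embedding exists with probability $1-e^{-\Omega(\ell)}$. Working upward from the leaves, call $e_a\in E_a$ \emph{good} if, for each child $b$ of $a$, it is joined to a good element of $E_b$. Let $\rho_a$ be the fraction of good elements of $E_a$, and $d_a$ the number of proper descendants of $a$. We claim that $\rho_a\geq(p/4)^{d_a}$. At a leaf, $\rho_a=1$. At any other vertex $a$, condition on the good sets of its children, and suppose that they satisfy the claim. The elements of $E_a$ are then good independently, each with probability
\[
\prod_{b}\big(1-e^{-p\rho_b}\big)\geq\prod_b\frac p2\Big(\frac p4\Big)^{d_b}\geq2\Big(\frac p4\Big)^{d_a},
\]
where $b$ runs over the children of $a$ and $d_a=\sum_b(d_b+1)$. Since $\ell^h(p/4)^{d_a}\geq\ell^h(p/4)^D=4^{-D}\ell$, the Chernoff bound gives the claim for $a$ with probability $1-e^{-\Omega(\ell)}$. By induction, $E_0$ contains a good element, and any such element extends to an embedding.

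Now list all embeddings by going through the $\ell^{k_0}$ elements of $E$, and choose one uniformly. The law of the joined pairs is invariant under separate permutations of $E_0,\dots,E_D$, and these act transitively on $E$. Given that an embedding exists, the chosen one, $e$, is therefore uniform on $E$.

For each edge $(a,b)$ of $\tau$, let $\beta_b$ be the right-hand side of the first collected equation joining $e_a$ and $e_b$. Return $e$ and $y=\phi_\tau\beta$. All choices so far depend only on the left-hand sides. In the planted case, we thus have $\beta_b=X(e_a)+X(e_b)+\xi_b$, with independent Bernoulli variables $\xi_b$ that are independent of $e$. The sums in \eqref{eq:phi} telescope, and give $y=s(e)+\phi_\tau\xi$. In the null case, $\beta$ is uniform and independent of $e$, and so is $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
Take $k=k_0$. By \eqref{eq:s}, $f(s(e))$ is a fixed predicate $P$ of the $k_0$ secret bits indexed by $e$. This predicate is balanced, because it is the composition of $f$ with a surjective linear map.

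Let $m'=O(\ell^\alpha\log\ell)$. Apply Lemma~\ref{lem:rejection} $m'$ times, with the pair $(c,\phi_{\tau(c)})$ of Proposition~\ref{prop:bernoulli} and the probe of Lemma~\ref{lem:treeprobe}. The expected number of calls is $O(m')$. In the planted case we obtain $m'$ pairs $(e,f(s(e)))$ with independent uniform $e$, and in the null case we obtain independent uniform signs. The total variation error is at most
\[
m'\big(4^D\eta_\delta^{w+1}+e^{-\Omega(\ell)}\big)=O(\ell^{-\delta}\log\ell).
\]
The expected number of equations is $O(\ell^{h-2}\log\ell)=o(N^{h-1})$, so stopping after $N^{h-1}$ equations costs a further $o(1)$. A distinguisher for the $m'$ pairs would contradict Conjecture~\ref{conj:scalar} with arity $2h$ and $\eps=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
Let $\omega_1,\dots,\omega_D$ be the standard basis of $G=\dF_2^D$, and let $\omega_0$ be the all-ones vector. Label the first $k_0$ modes by the pairs $(a,j)$, and put $z^{(a,j)}_i=x_i\omega_a$ for $i\in V_{a,j}$. On the other $k-k_0$ modes, put $z=0$. The sum of the values of $z$ along a tuple of indices is then $s(e)$, where $e$ consists of its first $k_0$ indices.

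We extend the probe of Lemma~\ref{lem:treeprobe} by drawing the last $k-k_0$ indices and $g_1,\dots,g_k\in G$ uniformly, and adding $g_1+\dots+g_k$ to $y$. This gives a probe for the argument of $f$ in \eqref{eq:tensor}. The preceding proof now shows that $T_{f,z}$ is pseudorandom at any number $O(\ell^\alpha\log\ell)$ of entries. Its side is $n=2^D\ell$, and it lies in $\cO_k(\nu)$, where $\nu$ lists the nonzero values of $|\hat f|$. Lemma~\ref{lem:recovery} with $m=n^\alpha$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:lwe}}\label{app:lwe}

\begin{proposition}\label{prop:legendre}
Let $\chi$ be supported on $\{-w,\dots,w\}$, and let $W$ be $8$ times the product of the primes up to $2w+1$. Let $q\equiv1\pmod W$ be a prime with $q\chi(0)\geq2$. Then the function
\begin{equation}\label{eq:legendre}
f(s)=\Big(\frac sq\Big)+\ind_{s=0}-\frac1q,\qquad s\in\dZ_q,
\end{equation}
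where $(\frac sq)$ is the Legendre symbol, absorbs $\chi$ with error zero.
\end{proposition}

\begin{proof}
Let $Q_+$ be the set of nonzero squares modulo $q$ and $Q_-$ the set of non-squares. The function $f$ is constant on $Q_+\cup\{0\}$ and on $Q_-$. Since $q\equiv1\pmod8$, both $-1$ and $2$ lie in $Q_+$. By quadratic reciprocity, so does every odd prime up to $2w+1$. Hence all nonzero integers of absolute value at most $2w+1$ lie in $Q_+$.

Let $\phi$ be multiplication by $v$, and draw $(c,v)$ from the following mixture:
\begin{enumerate}
\item with probability $1/(q\chi(0))$, take $v$ uniform on $Q_+$ and $c=0$;
\item with probability $(q-1)/(2q)$, take $v$ uniform on $Q_-$ and $c=(w+1)v$;
\item otherwise, take $v$ uniform on $Q_+$ and $c=(w+1)v$.
\end{enumerate}
The first two probabilities are at most $1/2$, so the mixture is well defined. In the first case, $c-v\xi$ is zero if $\xi=0$ and uniform on $Q_+$ otherwise. In the second and third cases, $c-v\xi=(w+1-\xi)v$ is uniform on $Q_-$ and on $Q_+$, respectively. In all three cases, $f(c-v\xi)=f(c)$.

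Overall, $c-v\xi$ gives mass $1/q$ to zero and to each element of $Q_-$, and the remaining mass is spread evenly on $Q_+$. It is therefore uniform on $\dZ_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lwe}]
We may assume that $\eps<1/2$. Choose $w=\Theta(\sqrt{\log N})$ such that the Gaussian noise exceeds $w$ in absolute value with probability at most $N^{-k}$. Let $\chi'$ be its law conditioned on $[-w,w]$. Replacing $\chi$ by $\chi'$ changes the law of $N^{k/2}$ equations by $o(1)$ in total variation.

Define $W$ as in Proposition~\ref{prop:legendre}. Chebyshev's bound on the product of primes gives $W=e^{O(w)}$. Linnik's theorem \cite{Lin} states that the least prime $q\equiv1\pmod W$ is at most $W^{C_0}$ for an absolute constant $C_0$. So $q=e^{O(\sqrt{\log N})}$, and $q$ can be found by direct search. Since $q\to\infty$ and $\chi'(0)$ is bounded below, Proposition~\ref{prop:legendre} applies to $\chi'$.

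The function \eqref{eq:legendre} has mean zero and satisfies $1/2\leq|f|\leq2$. Quadratic Gauss sums have modulus $\sqrt q$, so
\[
\sqrt q-1\leq q\,|\hat f(\psi)|\leq\sqrt q+1
\]
for every nontrivial character $\psi$. By \eqref{eq:fourier}, the unfolding of $T_{f,z}$ along each mode has rank $q-1$ and condition number $1+o(1)$. Conjugate characters give equal singular values. The real and imaginary parts of $u^{(j)}_\psi$, multiplied by $\sqrt{2/n}$, thus form an orthonormal basis of left singular vectors as $\psi$ runs over one character from each conjugate pair. Hence $T_{f,z}$ belongs to the class in the theorem, with $n=qN/k=N^{1+o(1)}$.

Let $m=\lceil n^{k/2-\eps}\rceil$. By Proposition~\ref{prop:reduction}, producing $mq\lceil\log n\rceil$ pairs takes at most $N^{k/2-\eps+o(1)}$ equations in expectation. As in the proof of Theorem~\ref{thm:tight}, Markov's inequality and Conjecture~\ref{conj:lwe} show that $T_{f,x}$ is pseudorandom at that many entries. We conclude with Lemma~\ref{lem:recovery}.
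\end{proof}

\section{Proof of Proposition~\ref{prop:evidence}}\label{app:evidence}

This is the standard expansion argument. Call a set of $t\geq1$ equations \emph{bad} if no variable occurs in exactly one of them. A bad set involves at most $kt/2$ variables. For $t\leq N^\gamma$, a given set is therefore bad with probability at most
\[
\binom{N}{\lfloor kt/2\rfloor}\Big(\frac{kt}{2N}\Big)^{kt}\leq\Big(\frac{\mathrm ekt}{2N}\Big)^{kt/2}.
\]
There are at most $(\mathrm eN^{k/2-\eps}/t)^t$ sets of size $t$. The probability that a bad set of size at most $N^\gamma$ exists is thus at most
\[
\sum_{t\geq1}\big(C_kN^{\gamma(k/2-1)-\eps}\big)^t=o(1).
\]

Fix left-hand sides with no such set, and consider a nontrivial character of the vector of right-hand sides. If it involves at most $N^\gamma$ equations, some variable occurs in exactly one of them, with an invertible coefficient. Averaging over this variable shows that the character has mean zero, which proves the first claim. For $\XOR_{k,D}(\eta)$, a character that involves more than $N^\gamma$ equations contains more than $N^\gamma$ independent noise bits. Each contributes a factor $1-2\eta$ to its mean, which proves the second claim. \qed

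\end{document}
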